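# Beyond Classical Queries: Quantum Lower Bounds for Testing Monotonicity and Unateness

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that every non-adaptive quantum algorithm for testing whether $f:\{0,1\}^n\to\{0,1\}$ is monotone needs $\Omega(\sqrt n/\log n)$ queries. This matches the classical tester of Khot, Minzer and Safra up to logarithmic factors. Adaptive quantum testers need only $\tilde O(n^{1/4})$ queries, so adaptivity, which gives almost no advantage to classical monotonicity testers, gives a quadratic one to quantum testers. The proof constructs a signed coupling between Talagrand's random DNFs and DNFs with a few negated literals.

For fully adaptive quantum algorithms, we prove that testing unateness of Boolean functions needs $\Omega(n^{1/3})$ queries, which separates it from monotonicity. We also show that testing monotonicity of real-valued functions on $[m]^d$ has quantum query complexity $\Theta(\sqrt{d\log m/\varepsilon})$.

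## 1 Introduction

A function $f:\{0,1\}^n\to\{0,1\}$ is *monotone* if it is non-decreasing in every variable. It is *unate* if it is non-decreasing or non-increasing in each variable. A tester for one of these properties has oracle access to $f$. With probability at least $2/3$, it must accept if $f$ has the property and reject if $f$ is $\varepsilon$-far from it, meaning that $f$ differs from every function with the property on at least an $\varepsilon$ fraction of the inputs.

Chen, Waingarten and Xie [CWX17] stated two conjectures about these problems: that adaptivity does not help monotonicity testers, and that unateness is strictly harder to test than monotonicity. Both are now essentially settled for classical testers. This paper settles both for testers that can query in superposition. The first becomes false, and the second remains true.

### 1.1 Previous work on monotonicity testing and unateness testing

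Take $\varepsilon$ to be a small constant. Both problems go back to Goldreich, Goldwasser, Lehman, Ron and Samorodnitsky [GGLRS00]. Khot, Minzer and Safra [KMS18] gave a non-adaptive monotonicity tester with $\tilde O(\sqrt n)$ queries, and [CWX17] showed that this is optimal among classical non-adaptive testers. The classical adaptive lower bound rose from $\tilde\Omega(n^{1/4})$ [BB16] to $\tilde\Omega(n^{1/3})$ [CWX17], and then to $\Omega(n^{1/2-c})$ for every $c>0$ [CCCPS25]. Unateness has classical complexity $\tilde\Theta(n^{2/3})$ [CWX17, CW19]. For real-valued functions on $[m]^d$, monotonicity has classical complexity $\Theta(d\log m)$ [CS13, CS14].

Much less is known about quantum testers; see [MdW16] for a survey of that area. Belovs and Blais [BB15] gave an adaptive quantum monotonicity tester with $\tilde O(n^{1/4}/\sqrt\varepsilon)$ queries. Naik [Nai26] proved upper and lower bounds in the weaker model where the tester receives copies of a state encoding $f$. That lower bound uses a block construction, Poissonization and fidelity estimates. We know of no published polynomial lower bound on quantum *queries* for any of the problems above.

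The classical proofs do not carry over, even to one round of quantum queries. They condition on the answers seen so far, and a quantum algorithm has no such transcript. The loss is real: one round suffices for Fourier sampling, which speeds up other testing problems [BFNR08, AS07]. For instance, the no-instances of [CCCPS25] hide a single variable of constant influence, and Fourier sampling exposes such a variable at once.

### 1.2 Our results

Our main theorem says that quantum queries made in parallel are essentially no better than classical ones.

**Theorem 1 (Non-adaptive monotonicity).** *There is a constant $\varepsilon_0>0$ such that, for all $n^{-1/2}\le\varepsilon\le\varepsilon_0$, every non-adaptive quantum algorithm for testing whether $f:\{0,1\}^n\to\{0,1\}$ is monotone or $\varepsilon$-far from monotone makes $\Omega\big(\sqrt n/(\varepsilon\log n)\big)$ queries.*

The algorithm may have two-sided error, entangle its queries arbitrarily, and measure the answers jointly. For constant $\varepsilon$ the bound is tight up to logarithmic factors, by [KMS18]. Throughout the stated range it is the square of the adaptive upper bound of [BB15], again up to logarithmic factors.

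One round of $q$ queries can prepare $q$ copies of $2^{-n/2}\sum_x|x,f(x)\rangle$. So the same lower bound holds for the number of such copies, and for the number of Fourier samples.

The next two theorems hold against arbitrary adaptive algorithms.

**Theorem 2 (Unateness).** *Every quantum algorithm for testing whether $f:\{0,1\}^n\to\{0,1\}$ is unate or $(1/60)$-far from unate makes $\Omega(n^{1/3})$ queries.*

Together with [BB15], this shows that unateness is polynomially harder than monotonicity for quantum testers.

**Theorem 3 (Real-valued monotonicity).** *Let $m$ be a power of two, let $D=d\log m$, and let $2^{-D/2}\le\varepsilon\le 1/80$. The quantum query complexity of testing whether $f:[m]^d\to\mathbb R$ is monotone or $\varepsilon$-far from monotone is $\Theta(\sqrt{D/\varepsilon})$.*

The table gives the bounds for constant $\varepsilon$.

| Quantum testers | Upper bound | Lower bound (this work) |
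|---|---|---|
| Boolean monotonicity, non-adaptive | $\tilde O(\sqrt n)$, classical [KMS18] | $\tilde\Omega(\sqrt n)$ |
| Boolean monotonicity, adaptive | $\tilde O(n^{1/4})$ [BB15] | |
| Boolean unateness, adaptive | $\tilde O(n^{2/3})$, classical [CW19] | $\Omega(n^{1/3})$ |
| Real-valued monotonicity, adaptive | $O(\sqrt{d\log m})$, from [CS13, BHMT02] | $\Omega(\sqrt{d\log m})$ |

We do not determine the adaptive quantum complexity of Boolean monotonicity, and we do not know whether Theorem 2 is tight.

### 1.3 An overview of our construction for Theorem 1

Take $\varepsilon$ constant. A yes-function is a version of Talagrand's random DNF [Tal96]. Its terms have about $\sqrt n$ positive literals, and a point near the middle layer satisfies $\Theta(1)$ of them on average. In a no-function each term also has $\Theta(1)$ negated literals on average. Hard instances of this kind originate in [BB16] and [CWX17].

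We make two choices that turn approximate symmetries into exact ones. First, the terms form a Poisson process. A monotone term $T$ has intensity $\lambda a^{|T|}$. A term with positive variables $A$ and negated variables $B$ has intensity $\lambda\alpha^{|A|}b^{|B|}$. Second, we tune the parameters so that
$$1+a=(1+\alpha)(1+b).$$

To see why, let $x,y$ lie in the middle layer and have $k$ common ones. Then they also have $k$ common zeros. The terms satisfied by both have total intensity $\lambda(1+a)^k$ in the first process and $\lambda(1+\alpha)^k(1+b)^k$ in the second. These are equal, so on the middle layer the two processes have identical pair correlations.

### 1.4 An overview of the proof of Theorem 1

Keep the randomness of the function in a register that the algorithm cannot touch. An isometry applied to this register does not affect the algorithm. It therefore suffices to find one isometry that carries the yes-state close to the no-state, whichever $q$ points are queried. Comparing purifications in this way is familiar from quantum estimation theory [FI08].

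The equality of pair correlations supplies an isometry between the spaces of functions of a single term. It lifts to the two Poisson processes by second quantization.

This isometry acts like a coupling of the two distributions that is allowed negative weights. The negative weights come from the identity $\overline{x_i}=1-x_i$: a negated literal is an absent literal minus a positive one. No true coupling could work, since a no-function is far from every yes-function.

For a fixed set of query points, the negative weights matter only on coordinates where two points satisfying a common term disagree. Such points are typically within distance $O(\sqrt n\log n)$ of each other, and each coordinate contributes weight $O(1/n)$. The signed coupling is therefore within $O(q\log n/\sqrt n)$ of a true coupling under which all $q$ answers agree.

**Organization.** Section 2 collects the tools. Theorems 1, 2 and 3 are proved in Sections 3, 4 and 5, respectively. Section 6 lists open problems.

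## 2 Preliminaries

### 2.1 Notation

We write $[n]=\{1,\dots,n\}$, and $\log$ is to base two. For $x\in\{0,1\}^n$, $|x|$ is the Hamming weight and $x^{(i)}$ is $x$ with bit $i$ flipped. We write $S\subseteq x$ if $x_i=1$ for all $i\in S$. The norm $\|\cdot\|_1$ is the sum of the absolute values of the entries. We assume that $n$ is sufficiently large.

A *violating pair* of $f$ is a pair $x\prec y$ with $f(x)>f(y)$. If $f$ has $k$ disjoint violating pairs, then every monotone function differs from $f$ on at least $k$ points.

### 2.2 Quantum testers

A query to a function with values in $\mathbb Z_K$ is the unitary $|x,z\rangle\mapsto|x,z+f(x)\rangle$. For Boolean $f$, a Hadamard gate on the last qubit turns it into $|x,y\rangle\mapsto(-1)^{yf(x)}|x,y\rangle$.

A *non-adaptive* $q$-query algorithm prepares any state on $q$ query registers and a workspace, applies the oracle to all $q$ registers, and measures.

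We use the following known results.

**Fact 2.1** ([BBCMW01, AS04]). *The acceptance probability of a $q$-query quantum algorithm is a real linear combination of products of at most $2q$ indicators of the form $\mathbf 1[f(x)=c]$.*

**Fact 2.2** (Zhandry). *A $q$-query quantum algorithm has advantage $O(q^3/m)$ in each of the following tasks.*

1. [Zha15] *Distinguishing a uniformly random permutation of $[m]$ from a uniformly random function $[m]\to[m]$.*
2. [Zha12] *For a finite set $X$ and a distribution $\mathcal P$ on a finite set, distinguishing a function on $X$ with independent values drawn from $\mathcal P$ from the function $t\mapsto y_{h(t)}$. Here $y_1,\dots,y_m$ are drawn independently from $\mathcal P$, and $h:X\to[m]$ is uniformly random.*

**Fact 2.3** (Markov's inequality for polynomials). *If a polynomial of degree at most $k$ maps $[0,1]$ into $[0,1]$, then its derivative is at most $k^2$ in absolute value on $[0,1]$.*

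### 2.3 Poisson processes

Let $\mu$ be a positive measure on a finite set. The Poisson process with intensity $\mu$ is the random multiset $\omega$ in which each element $T$ appears $\mathrm{Poisson}(\mu(T))$ times, independently. Write $\mathcal H_\mu$ for the space of square-integrable functions of $\omega$.

For a real function $u$ on the underlying set, define
$$\mathcal E_\mu(u)=e^{-\int u\,d\mu}\prod_{T\in\omega}\big(1+u(T)\big)\ \in\ \mathcal H_\mu .$$
The Poisson generating function gives $\mathbb E\prod_{T\in\omega}(1+g(T))=e^{\int g\,d\mu}$. Taking $g=u+u'+uu'$ yields
$$\langle\mathcal E_\mu(u),\mathcal E_\mu(u')\rangle=\exp\langle u,u'\rangle_\mu. \tag{1}$$

The next lemma is the standard second quantization of an isometry; see [LP17, Chapter 18] for background.

**Lemma 2.4.** *Let $W:L^2(\mu)\to L^2(\nu)$ be a real linear isometry. There is a linear isometry $U$, from the span of the vectors $\mathcal E_\mu(u)$ into $\mathcal H_\nu$, with $U\mathcal E_\mu(u)=\mathcal E_\nu(Wu)$ for all $u$.*

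*Proof.* By (1), the assignment $\mathcal E_\mu(u)\mapsto\mathcal E_\nu(Wu)$ preserves all inner products. It therefore extends to a well-defined linear isometry on the span. ∎

## 3 Non-Adaptive Monotonicity Lower Bound

### 3.1 Distributions

Fix an integer $h$ with $2\le h\le\sqrt n$, and set
$$\alpha=\frac1h,\qquad b=\frac1n,\qquad a=\alpha(1+b)+b,\qquad \lambda=(1+a)^{-n/2}.$$
Then $1+a=(1+\alpha)(1+b)$. Call $x\in\{0,1\}^n$ a *middle* point if $\big||x|-n/2\big|\le h$. There are $\Theta(h2^n/\sqrt n)$ middle points.

Both distributions set $f(x)=0$ when $|x|<n/2-h$, and $f(x)=1$ when $|x|>n/2+h$. On a middle point, $f(x)=1$ if and only if $x$ satisfies at least one term of a random multiset $\omega$.

- In $\mathcal D_{\rm yes}$, a term is a set $T\subseteq[n]$, and $x$ satisfies it if $T\subseteq x$. The multiset $\omega$ is Poisson with intensity $\mu(T)=\lambda a^{|T|}$.
- In $\mathcal D_{\rm no}$, a term is a pair $(A,B)$ of disjoint subsets of $[n]$, and $x$ satisfies it if $x$ is $1$ on $A$ and $0$ on $B$. The multiset $\omega$ is Poisson with intensity $\nu(A,B)=\lambda\alpha^{|A|}b^{|B|}$.

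**Lemma 3.1.** *Every function in the support of $\mathcal D_{\rm yes}$ is monotone.*

*Proof.* An OR of monotone terms is monotone. Setting the lowest layers to $0$ and the highest layers to $1$ preserves monotonicity. ∎

**Lemma 3.2.** *There are constants $c_0,c_1\in(0,1/2]$ such that $f\sim\mathcal D_{\rm no}$ is $(c_1h/\sqrt n)$-far from monotone with probability at least $c_0$.*

*Proof.* Consider a pair $(x,i)$ such that $x_i=0$ and both $x$ and $y=x^{(i)}$ are middle points. Let $\mathcal S$ be the union of three sets of terms:

- those satisfied by $x$;
- those satisfied by $y$;
- those of the form $(A,\{i'\})$ with $A\subseteq y$.

Let $\mathcal T\subseteq\mathcal S$ be the set of terms $(A,\{i\})$ with $A\subseteq x$. Call $(x,i)$ *good* if $\omega$ has exactly one element in $\mathcal S$, counted with multiplicity, and that element lies in $\mathcal T$.

The terms satisfied by a middle point $z$ have total intensity
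$$\lambda(1+\alpha)^{|z|}(1+b)^{n-|z|}=(1+\alpha)^{|z|-n/2}(1+b)^{n/2-|z|}=O(1).$$
The third set has intensity at most $nb\lambda(1+\alpha)^{|y|}=O(1)$. So $\nu(\mathcal S)=O(1)$. Also $\nu(\mathcal T)=b\lambda(1+\alpha)^{|x|}=\Omega(1/n)$. Hence $(x,i)$ is good with probability $\nu(\mathcal T)e^{-\nu(\mathcal S)}=\Omega(1/n)$.

If $(x,i)$ is good, then $f(x)=1$ and $f(y)=0$, so $(x,y)$ is a violating pair. These violating pairs are disjoint, for three reasons.

- No point is a lower endpoint of one pair and an upper endpoint of another, since its value would be both $1$ and $0$.
- Two good pairs with the same lower endpoint $x$ would give two terms satisfied by $x$.
- Two good pairs with the same upper endpoint $y$ would give two terms in the third set.

Let $M$ be the number of middle points. There are $\Omega(nM)$ candidates $(x,i)$, so the expected number of good pairs is $\Omega(M)$. By disjointness the number never exceeds $M$. It is therefore $\Omega(M)=\Omega(h2^n/\sqrt n)$ with probability $\Omega(1)$. ∎

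The rest of the section proves the following lemma.

**Lemma 3.3.** *For every non-adaptive quantum algorithm with $q\le n$ queries, the acceptance probabilities under $\mathcal D_{\rm yes}$ and $\mathcal D_{\rm no}$ differ by $O\big(\sqrt{qh\log n/n}\big)$.*

*Proof of Theorem 1 assuming Lemma 3.3.* Let $\varepsilon_0=c_1/2$ and $h=\lceil\varepsilon\sqrt n/c_1\rceil$. Then $2\le h\le\sqrt n$.

Given a tester, run a constant number of copies in parallel and take the majority, so that the error is at most $c_0/4$. The resulting algorithm is still non-adaptive. By Lemmas 3.1 and 3.2, its two acceptance probabilities differ by at least $c_0/2$. By Lemma 3.3, it makes $\Omega(n/(h\log n))=\Omega(\sqrt n/(\varepsilon\log n))$ queries. ∎

### 3.2 An isometry between the two distributions

We first define an isometry for a single coordinate. In a yes-term, a coordinate is absent or positive. Give these states, written $\circ$ and $+$, the weights $1$ and $a$. In a no-term, a coordinate is absent, positive or negated. Give the states $\circ,+,-$ the weights $1,\alpha,b$. Then $\mu$ and $\nu$ are each $\lambda$ times the $n$-fold product of these weights.

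Let $c=\sqrt{1+b}$. Define a linear map $W_1$ between the two weighted $L^2$ spaces by
$$W_1\mathbf 1_\circ=c^{-1}(\mathbf 1_\circ+\mathbf 1_-),\qquad W_1(\mathbf 1_\circ+\mathbf 1_+)=c\,(\mathbf 1_\circ+\mathbf 1_+).$$
The two arguments have squared norms $1$ and $1+a$, and inner product $1$. Their images have squared norms $(1+b)/c^2=1$ and $c^2(1+\alpha)=1+a$, and inner product $1$. So $W_1$ is an isometry, and so is
$$W=W_1^{\otimes n}:L^2(\mu)\to L^2(\nu).$$

Let $e(\tau,\tau')=c\,\langle W_1\mathbf 1_\tau,\mathbf 1_{\tau'}\rangle$. Direct calculation gives the following values.

| $e(\tau,\tau')$ | $\tau'=\circ$ | $\tau'=+$ | $\tau'=-$ |
|---|---|---|---|
| $\tau=\circ$ | $1$ | $0$ | $b$ |
| $\tau=+$ | $b$ | $\alpha(1+b)$ | $-b$ |

If $\tau_i$ and $\tau_i'$ are the states of coordinate $i$ in $T$ and in $(A,B)$, then
$$\langle W\mathbf 1_T,\mathbf 1_{(A,B)}\rangle_\nu=\lambda(1+b)^{-n/2}\prod_{i=1}^n e(\tau_i,\tau_i'). \tag{2}$$
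In particular, this vanishes unless $A\subseteq T$.

Let $U$ be the isometry obtained from $W$ by Lemma 2.4. It does not depend on the queries.

**Lemma 3.4.** *Let $x_1,\dots,x_q$ be middle points with $q\le n$, and let $\varphi$ map subsets of $[q]$ to $\{\pm1\}$. Let $\Phi_{\rm yes}\in\mathcal H_\mu$ and $\Phi_{\rm no}\in\mathcal H_\nu$ be the random variable $\varphi(\{j:f(x_j)=1\})$ under the two distributions. Then $\Phi_{\rm yes}$ lies in the domain of $U$, and*
$$\langle U\Phi_{\rm yes},\Phi_{\rm no}\rangle\ge1-O(qh\log n/n).$$

*Proof of Lemma 3.3 assuming Lemma 3.4.* Write the state before the queries as $\sum_X|X\rangle|\psi_X\rangle$, where $X=(x_1,y_1,\dots,x_q,y_q)$. The oracle multiplies the summand $X$ by $(-1)^{\sum_jy_jf(x_j)}$.

Regard this sign as a unit vector $\Phi^X_{\rm yes}\in\mathcal H_\mu$ or $\Phi^X_{\rm no}\in\mathcal H_\nu$. Points outside the middle layers contribute the same fixed sign in both cases. So Lemma 3.4 applies to each $X$, using only its middle points.

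Consider the unit vectors
$$\Psi=\sum_X|X\rangle|\psi_X\rangle\otimes U\Phi^X_{\rm yes},\qquad \Psi'=\sum_X|X\rangle|\psi_X\rangle\otimes\Phi^X_{\rm no}.$$
Tracing out the last factor of $\Psi'$ gives the algorithm's state averaged over $\mathcal D_{\rm no}$. Since $U$ preserves inner products, tracing out the last factor of $\Psi$ gives its state averaged over $\mathcal D_{\rm yes}$. Moreover,
$$\langle\Psi,\Psi'\rangle=\sum_X\|\psi_X\|^2\,\langle U\Phi^X_{\rm yes},\Phi^X_{\rm no}\rangle\ge1-O(qh\log n/n).$$
The acceptance probabilities differ by at most $2\|\Psi-\Psi'\|=O(\sqrt{qh\log n/n})$. ∎

### 3.3 Signatures and the signed coupling

Fix middle points $x_1,\dots,x_q$. The *signature* of a term of either kind is the set of $j\in[q]$ such that $x_j$ satisfies it. The set $\{j:f(x_j)=1\}$ is the union of the signatures of the terms in $\omega$. Denote it by $Z_{\rm yes}$ or $Z_{\rm no}$.

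For nonempty $C,C'\subseteq[q]$, let $I_C$ be the indicator of the yes-terms with signature $C$. Let $I'_{C'}$ be the indicator of the no-terms with signature $C'$. Define
$$\hat\mu(C)=\int I_C\,d\mu,\qquad \hat\nu(C')=\int I'_{C'}\,d\nu,\qquad \hat w(C,C')=\langle WI_C,I'_{C'}\rangle_\nu .$$

Extend $\hat w$ to a function $\kappa$ on all pairs of subsets of $[q]$. Put $\kappa(\emptyset,\emptyset)=0$, and for nonempty $C,C'$ put
$$\kappa(C,C')=\hat w(C,C'),\qquad \kappa(C,\emptyset)=\hat\mu(C)-\sum_{C''\neq\emptyset}\hat w(C,C''),\qquad \kappa(\emptyset,C')=\hat\nu(C')-\sum_{C''\ne\emptyset}\hat w(C'',C').$$

Real functions on pairs of subsets form a commutative algebra under convolution with respect to union:
$$(\sigma*\sigma')(Z,Z')=\sum_{C_1\cup C_2=Z,\ \ C_1'\cup C_2'=Z'}\sigma(C_1,C_1')\,\sigma'(C_2,C_2').$$
Its unit $\delta$ is the point mass at $(\emptyset,\emptyset)$, and $\|\sigma*\sigma'\|_1\le\|\sigma\|_1\|\sigma'\|_1$. Write $s(\sigma)$ for the sum of the entries of $\sigma$. Using the exponential series in this algebra, define
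$$\Pi_\sigma=\exp\big(\sigma-s(\sigma)\,\delta\big).$$

If $\sigma\ge0$, then $\Pi_\sigma$ is a probability distribution: draw a Poisson process of pairs with intensity $\sigma$ and take the union in each component. For our signed $\kappa$, the measure $\Pi_\kappa$ is the signed coupling described in Section 1.4.

**Lemma 3.5.** *For all real functions $\varphi,\varphi'$ on subsets of $[q]$, the vector $\varphi(Z_{\rm yes})$ lies in the domain of $U$, and*
$$\langle U\varphi(Z_{\rm yes}),\varphi'(Z_{\rm no})\rangle=\sum_{Z,Z'}\Pi_\kappa(Z,Z')\,\varphi(Z)\,\varphi'(Z').$$

*Proof.* For $E\subseteq[q]$, let $\varphi_E(Z)=\mathbf 1[Z\cap E=\emptyset]$. By inclusion–exclusion these functions span all functions on subsets of $[q]$. So we may take $\varphi=\varphi_E$ and $\varphi'=\varphi_{E'}$.

Let $\beta=1-\varphi_E$ and $\beta'=1-\varphi_{E'}$; both vanish at $\emptyset$. Put
$$u=-\sum_{C\neq\emptyset}\beta(C)I_C,\qquad v=-\sum_{C'\neq\emptyset}\beta'(C')I'_{C'}.$$
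Then $\varphi_E(Z_{\rm yes})=\prod_{T\in\omega}(1+u(T))=e^{\int u\,d\mu}\mathcal E_\mu(u)$, which lies in the domain of $U$. Likewise $\varphi_{E'}(Z_{\rm no})=e^{\int v\,d\nu}\mathcal E_\nu(v)$. By (1), the left side of the claimed identity is the exponential of
$$\int u\,d\mu+\int v\,d\nu+\langle Wu,v\rangle_\nu=-\sum_C\hat\mu(C)\beta(C)-\sum_{C'}\hat\nu(C')\beta'(C')+\sum_{C,C'}\hat w(C,C')\beta(C)\beta'(C'). \tag{3}$$

For the right side, note that $\varphi_E(C_1\cup C_2)=\varphi_E(C_1)\varphi_E(C_2)$. Hence the map $\sigma\mapsto\sum\sigma(Z,Z')\varphi_E(Z)\varphi_{E'}(Z')$ is an algebra homomorphism. The right side is therefore the exponential of
$$\sum_{C,C'}\kappa(C,C')\big[(1-\beta(C))(1-\beta'(C'))-1\big].$$
The row and column sums of $\kappa$ at nonempty sets are $\hat\mu$ and $\hat\nu$, so this expression equals (3). ∎

The main estimate says that $\kappa$ is nearly nonnegative and diagonal. Its proof is in Section 3.4.

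**Lemma 3.6 (Coupling Lemma).** *If $q\le n$, there is a $\kappa_0\ge0$, supported on pairs $(C,C)$, with $\|\kappa-\kappa_0\|_1=O(qh\log n/n)$.*

*Proof of Lemma 3.4 assuming Lemma 3.6.* Let $\eta=\|\kappa-\kappa_0\|_1$. We may assume $\eta\le1$, because the inner product of two unit vectors is at least $-1$.

The measure $\Pi_{\kappa_0}$ is a probability distribution on pairs $(Z,Z)$. Also $\Pi_\kappa=\Pi_{\kappa_0}*\Pi_{\kappa-\kappa_0}$. Therefore
$$\|\Pi_\kappa-\Pi_{\kappa_0}\|_1\le\|\Pi_{\kappa-\kappa_0}-\delta\|_1\le e^{2\eta}-1=O(\eta).$$
Since $\varphi^2=1$, we have $\sum\Pi_{\kappa_0}(Z,Z')\varphi(Z)\varphi(Z')=1$. Lemma 3.5 now gives $\langle U\Phi_{\rm yes},\Phi_{\rm no}\rangle\ge1-O(\eta)$. ∎

### 3.4 Proof of the coupling lemma

For $S\subseteq[n]$, define
$$G(S)=\{j:S\subseteq x_j\},\qquad p(S)=\alpha^{|S|}(1+\alpha)^{-n/2}=\lambda(1+b)^{n/2}\alpha^{|S|}.$$

When $G(S)\ne\emptyset$, partition $[n]$ into three sets:

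- $O(S)$, where all the points $x_j$ with $j\in G(S)$ are $1$;
- $N(S)$, where they are all $0$;
- $\Delta(S)$, where they disagree.

Note that $S\subseteq O(S)$. Since the points are middle points, both $|O(S)|$ and $|N(S)|$ lie within $h+|\Delta(S)|$ of $n/2$.

For nonempty $C$, let $\pi(C)=\sum_{S:\,G(S)=C}p(S)$. Let $\kappa_0(C,C)=\pi(C)$, and let $\kappa_0$ be zero elsewhere. Put
$$\eta_0=\frac1n\sum_{S:\,G(S)\ne\emptyset}p(S)\,\big(h+|\Delta(S)|\big).$$

**Claim 3.7.** *Each of $\|\hat\mu-\pi\|_1$, $\|\hat\nu-\pi\|_1$ and $\|\hat w-\kappa_0\|_1$ is $O(\eta_0)$.*

*Proof.* We split each of $\hat\mu,\hat\nu,\hat w$ into contributions indexed by $S$. In every case the signatures involved are subsets of $G(S)$, so only sets with $G(S)\neq\emptyset$ contribute.

Fix such an $S$ and drop it from the notation $G,O,N,\Delta$. It suffices to show that its contribution is within $O(p(S)(h+|\Delta|)/n)$, in $\ell_1$, of a point mass $p(S)$ at $G$, or at $(G,G)$ in the case of $\hat w$. Since $b=1/n$, we have
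$$(1+b)^t=1+O(|t|/n)\quad\text{for }|t|\le n,\qquad (1+3b)^{|\Delta|}-1=O(|\Delta|/n). \tag{4}$$

*The measure $\hat\mu$.* Expand $a^{|T|}=\sum_{S\subseteq T}(\alpha(1+b))^{|S|}b^{|T\setminus S|}$, and write $T=S\cup R$ with $R$ disjoint from $S$. The signature of $T$ is empty if $R$ meets $N$.

If $R\subseteq O\setminus S$, the signature is $G$. These choices have total weight
$$\lambda\alpha^{|S|}(1+b)^{|S|}(1+b)^{|O|-|S|}=p(S)(1+b)^{|O|-n/2}.$$
The choices that avoid $N$ and meet $\Delta$ have $(1+b)^{|\Delta|}-1$ times this weight in total.

*The measure $\hat\nu$.* Group the terms $(A,B)$ by $A=S$. The signature is empty if $B$ meets $O$.

If $B\subseteq N$, the signature is $G$. These choices have total weight
$$\lambda\alpha^{|S|}(1+b)^{|N|}=p(S)(1+b)^{|N|-n/2}.$$
The choices that avoid $O$ and meet $\Delta$ have $(1+b)^{|\Delta|}-1$ times this weight in total.

*The measure $\hat w$.* Sum (2) over pairs of terms $T$ and $(A,B)$ with nonempty signatures, grouped by $A=S$. Coordinates in $S$ have state $(+,+)$. In a pair of nonzero weight, every other coordinate has state $(\circ,\circ)$, $(\circ,-)$, $(+,\circ)$ or $(+,-)$.

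- A coordinate in $O\setminus S$ cannot be negated in the no-term, whose signature would then be empty. This leaves $(\circ,\circ)$ and $(+,\circ)$. They have total weight $1+b$, and neither changes a signature.
- A coordinate in $N$ cannot be positive in the yes-term, for the same reason. This leaves $(\circ,\circ)$ and $(\circ,-)$. They have total weight $1+b$, and neither changes a signature.
- A coordinate in $\Delta$ has weight $1$ in state $(\circ,\circ)$. Its other three states have total absolute weight $3b$.

If every coordinate of $\Delta$ has state $(\circ,\circ)$, both signatures are $G$. These choices have total weight
$$\lambda(1+b)^{-n/2}\big(\alpha(1+b)\big)^{|S|}(1+b)^{|O|-|S|+|N|}=p(S)(1+b)^{-|\Delta|}.$$
All other choices have total absolute weight at most $(1+3b)^{|\Delta|}-1$ times this.

In each of the three cases, (4) gives the required bound. ∎

**Claim 3.8.** *If $q\le n$, then $\eta_0=O(qh\log n/n)$.*

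*Proof.* For a middle point $x$, we have $\sum_{S\subseteq x}p(S)=(1+\alpha)^{|x|-n/2}\le e$. Therefore
$$\sum_Sp(S)\,|G(S)|\le eq. \tag{5}$$

Let $\rho=8h\ln n$. Call a pair $(j,k)$ *distant* if $x_j$ and $x_k$ have Hamming distance more than $\rho$. If $G(S)$ contains no distant pair, then comparing each of its points with one fixed point of $G(S)$ gives $|\Delta(S)|\le\rho|G(S)|$. Otherwise we use $|\Delta(S)|\le n$.

The points of a distant pair have at most $n/2+h-\rho/2$ common ones. Using $\ln(1+\alpha)\ge\alpha/2$, we get
$$\sum_{S:\ j,k\in G(S)}p(S)\le(1+\alpha)^{h-\rho/2}\le e\,n^{-2}.$$
There are at most $q^2$ distant pairs. Together with (5), this gives
$$n\eta_0\le(h+\rho)\,eq+n\cdot q^2\cdot e\,n^{-2}=O(qh\log n).\qquad∎$$

*Proof of Lemma 3.6.* On pairs of nonempty sets, $\kappa-\kappa_0=\hat w-\kappa_0$. For nonempty $C$,
$$\kappa(C,\emptyset)=(\hat\mu-\pi)(C)-\sum_{C'\ne\emptyset}(\hat w-\kappa_0)(C,C'),$$
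and the analogous identity holds for $\kappa(\emptyset,C')$. Hence
$$\|\kappa-\kappa_0\|_1\le\|\hat\mu-\pi\|_1+\|\hat\nu-\pi\|_1+3\|\hat w-\kappa_0\|_1.$$
Claims 3.7 and 3.8 complete the proof. ∎

## 4 Unateness Lower Bound

As in [CWX17], a multiplexer sends each input to one of many literals, and the function fails to be unate when two of those literals have the same variable and opposite signs. Here the multiplexer can be public. The problem then reduces to Zhandry's collision bounds.

### 4.1 Distributions

Let $k$ be the largest integer with $2k2^k\le n/2$, so that $2^k=\Omega(n/\log n)$. The input has $m=\lceil n/2\rceil$ *action* variables $z_1,\dots,z_m$ and two blocks of *control* variables. Each block consists of $2^k$ disjoint monotone terms of size $k$. Any remaining variables are ignored.

A control assignment $y$ has *label* $t=(t_1,t_2)$ if $t_1$ is the only satisfied term in the first block and $t_2$ is the only satisfied term in the second. There are $L=4^k=\Omega(n^2/\log^2n)$ labels, all equally likely. A uniformly random $y$ has a label with probability
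$$\theta=\big((1-2^{-k})^{2^k-1}\big)^2\ge e^{-2}.$$

Given a table $\tau$ that maps labels to $[m]\times\{0,1\}$, define
$$f_\tau(y,z)=\begin{cases}0&\text{if some block has no satisfied term},\\ z_i\oplus\sigma&\text{if $y$ has label $t$ and $\tau(t)=(i,\sigma)$},\\ 1&\text{otherwise.}\end{cases}$$

- In $\mathcal D_{\rm yes}$, draw a function $g$ from labels to $[m]$, a permutation $\pi$ of $[m]$, and a string $r\in\{0,1\}^m$, all uniformly and independently. Set $\tau(t)=(\pi(g(t)),r_{g(t)})$.
- In $\mathcal D_{\rm no}$, the entries of $\tau$ are uniform and independent.

**Lemma 4.1.** *Every function in the support of $\mathcal D_{\rm yes}$ is unate.*

*Proof.* Raising a control variable can only enlarge the set of satisfied terms. So it either keeps the same case and label, or moves from the first case to a later one, or moves from the second case to the third. Thus $f_\tau$ is non-decreasing in the control variables. Since $\pi$ is a permutation, each action variable occurs in $\tau$ with at most one sign. ∎

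**Lemma 4.2.** *With probability $1-o(1)$, $f_\tau\sim\mathcal D_{\rm no}$ is $(1/60)$-far from unate.*

*Proof.* By a Chernoff bound, each of the $2m$ symbols $(i,\sigma)$ occurs at least $L/(4m)$ times in $\tau$, except with probability $2m\,e^{-L/(16m)}=o(1)$. Assume this holds, and let $f'$ be unate.

For each $i$, one of the literals $z_i,\overline{z_i}$ is opposite to the direction of $f'$ in $z_i$. Take a label carrying that literal, and split the inputs with this label into edges along $z_i$. On each edge, $f'$ differs from $f_\tau$ at one endpoint at least.

Different labels give disjoint sets of inputs. So the distance is at least
$$m\cdot\frac{L}{4m}\cdot\frac{\theta}{L}\cdot\frac12=\frac\theta8>\frac1{60}.\qquad∎$$

### 4.2 Proof of Theorem 2

A query to $f_\tau$ can be simulated with two queries to $\tau$. If $g$ and $r$ are known, a query to $\tau$ can be simulated with two queries to $\pi$.

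Start from $\mathcal D_{\rm yes}$ and replace $\pi$ by a uniformly random function. By Fact 2.2(1), the acceptance probability of a $q$-query tester changes by $O(q^3/m)$.

Now the pairs $(\pi(j),r_j)$, for $j\in[m]$, are independent and uniform, and $\tau(t)$ is the pair with index $g(t)$. By Fact 2.2(2), passing to $\mathcal D_{\rm no}$ changes the acceptance probability by another $O(q^3/m)$.

Lemmas 4.1 and 4.2 force a total change of at least $1/3-o(1)$. Hence $q=\Omega(n^{1/3})$. ∎

## 5 Real-Valued Monotonicity Lower Bound

The upper bound in Theorem 3 follows from known results. Chakrabarty and Seshadhri [CS13] give a distribution on comparable pairs of $[m]^d$ under which every $\varepsilon$-far function has a violating pair with probability $\Omega(\varepsilon/D)$. Amplitude amplification [BHMT02] finds one with $O(\sqrt{D/\varepsilon})$ queries.

For the lower bound we use random offsets on a binary tree, an idea from Belovs's classical lower bound on the line [Bel18]. We reverse each node independently, which makes the acceptance probability a polynomial of low degree.

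### 5.1 Distributions

Identify $[m]$ with $\{0,\dots,m-1\}$. Write each point as a string of $D$ bits, one coordinate after another, with the most significant bit of each coordinate first. The points are then the leaves of a binary tree of depth $D$. If $x\prec y$ in the grid, then at the first position where the strings differ, $x$ has $0$ and $y$ has $1$.

Let $K=100\cdot2^D$ and $j_0=\lceil\log(1/\varepsilon)\rceil$. The assumptions on $\varepsilon$ give $D'=D-j_0\ge D/3$.

For $p\in[0,1]$, define a distribution $\mathcal D_p$ as follows. Each internal node $v$ receives an independent uniform offset $o_v\in\{0,\dots,K-1\}$ and a bit $r_v$. At depths less than $j_0$ we set $r_v=0$. At all other depths $r_v=1$ independently with probability $p$, and we then call $v$ *reversed*.

If $v_1,\dots,v_D$ are the internal nodes on the path to a leaf with bits $x_1,\dots,x_D$, set
$$f(x)=\sum_{j=1}^DK^{D-j}\,\Big(\big(o_{v_j}+(x_j\oplus r_{v_j})\big)\bmod K\Big).$$

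Let $p^*=80\varepsilon/D'$.

**Lemma 5.1.** *A function from $\mathcal D_0$ is monotone with probability at least $0.99$. A function from $\mathcal D_{p^*}$ is $\varepsilon$-far from monotone with probability at least $0.89$.*

*Proof.* With probability at least $0.99$, no offset equals $K-1$. Suppose this holds. If the paths to $x$ and $y$ split at $v$, with $x$ taking the $0$-branch, then $f(x)<f(y)$ exactly when $r_v=0$. This proves the first statement.

For the second, let $Y$ be the fraction of leaves that lie below a reversed node. At a reversed node $v$, each pair of leaves $(v0u,v1u)$ is comparable in the grid and violating. Using only the topmost reversed nodes makes these pairs disjoint. So the distance to monotonicity is at least $Y/2$.

We have $\mathbb E Y=1-(1-p^*)^{D'}\ge1-e^{-80\varepsilon}\ge40\varepsilon$. Also, $Y$ is an average of $2^{j_0}\ge1/\varepsilon$ independent variables in $[0,1]$, one for each node at depth $j_0$. Chebyshev's inequality gives
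$$\Pr[Y<\mathbb EY/2]\le\frac{4}{2^{j_0}\,\mathbb EY}\le0.1.\qquad∎$$

**Lemma 5.2.** *The probability $P(p)$ that a $q$-query quantum algorithm accepts $f\sim\mathcal D_p$ is a polynomial in $p$ of degree at most $2q$.*

*Proof.* By Fact 2.1, it suffices to consider the probability that $f$ takes prescribed values at $2q$ or fewer points. These values prescribe the base-$K$ digits along the paths to those points.

Fix all the bits $r_v$. The digits at different nodes are then independent. At a node where the paths use only one child, the single relevant digit is uniform whatever $r_v$ is. So the probability depends only on the bits at nodes where the paths use both children, and there are fewer than $2q$ such nodes. Averaging over these bits gives a polynomial in $p$ of degree less than $2q$. ∎

### 5.2 Proof of Theorem 3

For a tester, Lemma 5.1 gives $P(0)\ge0.66$ and $P(p^*)\le1/3+0.11<0.45$. The polynomial $P$ maps $[0,1]$ into $[0,1]$. By Lemma 5.2 and Fact 2.3,
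$$0.2\le P(0)-P(p^*)\le4q^2p^*.$$
Hence $q=\Omega(\sqrt{D'/\varepsilon})=\Omega(\sqrt{D/\varepsilon})$. ∎

## 6 Discussion and Open Problems

The main remaining question is the adaptive quantum complexity of Boolean monotonicity. Theorem 1 shows that a polynomial saving over $\sqrt n$ requires adaptivity, but it does not limit how large that saving can be. The proof uses that all $q$ points are present in one basis state, so that the overlap is an average over fixed tuples of points. With several rounds, different query histories interfere and this reduction fails. The proof of Theorem 3 does handle adaptivity, but it needs a range of exponential size.

**Question 1.** Is the $\tilde O(n^{1/4})$-query tester of [BB15] optimal for Boolean functions?

The classical $\tilde\Omega(n^{2/3})$ bound for unateness also hides which variables control the multiplexer. Theorem 2 makes no use of this, so a stronger bound may hold.

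**Question 2.** Does quantum unateness testing need $n^{1/3+c}$ queries for some $c>0$? If so, the quantum speedup for this problem is less than quadratic.

## References

[AS04] S. Aaronson and Y. Shi. Quantum lower bounds for the collision and the element distinctness problems. *J. ACM*, 2004.

[AS07] A. Atıcı and R. Servedio. Quantum algorithms for learning and testing juntas. *Quantum Information Processing*, 2007.

[BBCMW01] R. Beals, H. Buhrman, R. Cleve, M. Mosca and R. de Wolf. Quantum lower bounds by polynomials. *J. ACM*, 2001.

[Bel18] A. Belovs. Adaptive lower bound for testing monotonicity on the line. *RANDOM*, 2018.

[BB15] A. Belovs and E. Blais. Quantum algorithm for monotonicity testing on the hypercube. *Theory of Computing*, 2015.

[BB16] A. Belovs and E. Blais. A polynomial lower bound for testing monotonicity. *STOC*, 2016.

[BHMT02] G. Brassard, P. Høyer, M. Mosca and A. Tapp. Quantum amplitude amplification and estimation. *Contemporary Mathematics* 305, 2002.

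[BFNR08] H. Buhrman, L. Fortnow, I. Newman and H. Röhrig. Quantum property testing. *SIAM J. Comput.*, 2008.

[CS13] D. Chakrabarty and C. Seshadhri. Optimal bounds for monotonicity and Lipschitz testing over hypercubes and hypergrids. *STOC*, 2013.

[CS14] D. Chakrabarty and C. Seshadhri. An optimal lower bound for monotonicity testing over hypergrids. *Theory of Computing*, 2014.

[CCCPS25] M. Chen, X. Chen, H. Cui, W. Pires and J. Stockwell. Boolean function monotonicity testing requires (almost) $n^{1/2}$ queries. arXiv:2511.04558, 2025.

[CW19] X. Chen and E. Waingarten. Testing unateness nearly optimally. *STOC*, 2019.

[CWX17] X. Chen, E. Waingarten and J. Xie. Beyond Talagrand functions: new lower bounds for testing monotonicity and unateness. *STOC*, 2017.

[FI08] A. Fujiwara and H. Imai. A fibre bundle over manifolds of quantum channels and its application to quantum statistics. *J. Phys. A*, 2008.

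[GGLRS00] O. Goldreich, S. Goldwasser, E. Lehman, D. Ron and A. Samorodnitsky. Testing monotonicity. *Combinatorica*, 2000.

[KMS18] S. Khot, D. Minzer and M. Safra. On monotonicity testing and Boolean isoperimetric-type theorems. *SIAM J. Comput.*, 2018.

[LP17] G. Last and M. Penrose. *Lectures on the Poisson Process*. Cambridge University Press, 2017.

[MdW16] A. Montanaro and R. de Wolf. A survey of quantum property testing. *Theory of Computing Graduate Surveys*, 2016.

[Nai26] P. Naik. Quantum copy complexity of testing monotonicity and other properties. arXiv:2611.33340, 2026.

[Tal96] M. Talagrand. How much are increasing sets positively correlated? *Combinatorica*, 1996.

[Zha12] M. Zhandry. How to construct quantum random functions. *FOCS*, 2012.

[Zha15] M. Zhandry. A note on the quantum collision and set equality problems. *Quantum Information and Computation*, 2015.
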